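\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oF}{{\overline{F}}}
\newcommand{\oK}{{\overline{K}}}
\newcommand{\ok}{{\overline{k}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defi}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{rema}[thm]{Remark}

\begin{document}

\title{A sharp fibration theorem for the weak Hilbert property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
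Let $f: Y\to Z$ be a proper morphism of smooth varieties over a field of characteristic zero, and suppose that $Z$ and the generic fibre have the weak Hilbert property (WHP). We prove that $Y$ has WHP if $f$ is smooth outside a closed subset of codimension at least three. Petersen proved this when $f$ is smooth and $Z$ has the strong Hilbert property. The number three is optimal: over every finitely generated field of characteristic zero we construct a counterexample with $Z=\Pp^1$, with $Y$ smooth and projective, and with reduced fibres. This disproves Petersen's general fibration conjectures. It also gives smooth projective varieties over $\Qq$ that have a dense set of rational points but do not have WHP. Finally, over finitely generated fields we determine exactly when the rational points lying on sections suffice to establish WHP.
\end{abstract}

\tableofcontents

\section{Introduction}
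\subsection{Previous work}

Corvaja and Zannier \cite{CZ} showed that a smooth projective variety over a number field can have the Hilbert property only if it is geometrically simply connected. To allow for non-trivial fundamental groups they introduced a weaker notion, in which \'etale covers are disregarded.

\begin{defi}
Let $Y$ be a normal variety over a field $K$ of characteristic zero. A subset of $Y(K)$ is {\bf thin} (resp. {\bf strongly thin}) if it is contained in $C(K)\cup\bigcup_{i=1}^r g_i(X_i(K))$, where $C\subsetneq Y$ is closed and the $g_i: X_i\to Y$ are covers of degree at least $2$ (resp. ramified covers). The variety $Y$ has {\bf HP} (resp. {\bf WHP}) if $Y(K)$ is not thin (resp. not strongly thin).
\end{defi}

They asked whether a smooth projective variety over a number field has WHP as soon as its rational points are dense, and suggested that a finite extension of the ground field might be needed (cf. \cite[Question-Conjecture 2]{CZ} and the survey \cite[\S1.4]{FJ}). The answer is positive for abelian varieties \cite{CDJLZ}. Without extension of the ground field, a singular counterexample is known (cf. \cite[\S1.4]{FJ}), and Kozachinskiy, Pasten and Vidaux \cite{KPV} observe that a Diophantine definition of $\Zz$ in $\Qq$ would also lead to a counterexample.

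Most proofs of HP or WHP use a fibration. For HP the situation is settled: it passes from the base and the fibres, or from the base and the generic fibre, to the total space (cf. \cite[Thm. 1.1]{BFP1}, \cite[Prop. 3.4]{BFP2}). Petersen conjectured the same for WHP.

\begin{conj}[{\cite[Conjecture 1.3]{Pet}}]\label{conj:fib}
Let $K$ be finitely generated of characteristic zero and let $f: Y\to Z$ be a surjective morphism of smooth $K$-varieties, where $Z$ has WHP. Each of the following conditions implies that $Y$ has WHP.
\begin{enumerate}
\item[(a)] The set of $z\in Z(K)$ such that $Y_z$ has WHP is not strongly thin.
\item[(b)] The generic fibre of $f$ has WHP over the function field of $Z$.
\end{enumerate}
\end{conj}

The version of (b) in which $Z$ has HP was raised by Bary-Soroker, Fehm and Petersen \cite[Question 3.6]{BFP2}. For smooth proper generic fibres it is \cite[Conjecture 1.8]{Pet}.

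Several cases of Conjecture \ref{conj:fib} are known. The mixed fibration theorems of Javanpeykar \cite{Jav} and Luger \cite{Lug} treat fibres with HP. Products of smooth proper varieties are treated in \cite[Thm. 1.9]{CDJLZ}, and part (a) for smooth proper morphisms with a section in \cite[Thm. 1.12]{Pet}. The result closest to ours is \cite[Thm. 1.6]{Pet}. It proves (b), over any field of characteristic zero, if $f$ is smooth and proper and $Z$ has HP.

\subsection{Main results}

Our first theorem removes the HP hypothesis from Petersen's theorem and allows singular fibres.

\begin{thm}\label{thm:A}
Let $K$ be a field of characteristic zero and $f: Y\to Z$ a proper dominant morphism of smooth $K$-varieties. Assume that $f$ is smooth outside a closed subset of codimension at least $3$ in $Y$. If $Z$ has WHP over $K$ and the generic fibre of $f$ has WHP over $R(Z)$, then $Y$ has WHP over $K$.
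\end{thm}

The codimension condition holds whenever $f$ is flat with normal fibres. The theorem proves Conjecture \ref{conj:fib}(b) for all smooth proper morphisms, and it can be iterated in towers, since it assumes of $Z$ exactly what it proves for $Y$. Together with \cite{CDJLZ} it gives the following extension of \cite[Cor. 1.9]{Pet}.

\begin{coro}\label{coro:ab}
Let $K$ be finitely generated of characteristic zero and let $Z$ be a smooth $K$-variety with WHP. Let $A/Z$ be an abelian scheme whose generic fibre has a dense set of $R(Z)$-points. Then $A$ has WHP.
\end{coro}

For instance $Z$ may be any dense open subset of an abelian variety with a dense set of rational points. In positive dimension such a base never has HP.

Our second theorem shows that Conjecture \ref{conj:fib} is false in general, and that the number $3$ in Theorem \ref{thm:A} cannot be lowered.

\begin{thm}\label{thm:B}
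Let $K$ be any finitely generated field of characteristic zero, for example $K=\Qq$. There are surjective morphisms $f: Y\to Z$ of smooth projective $K$-varieties with the following properties. The base $Z$, the generic fibre, and the fibres over all $K$-points of a dense open subset of $Z$ have WHP. The set $Y(K)$ is Zariski dense, but $Y$ does not have WHP. Moreover one can achieve either of the following.
\begin{enumerate}
\item[(a)] $Z$ is an abelian surface and the generic fibre is an abelian threefold.
\item[(b)] $Z=\Pp^1_K$ and all fibres of $f$ are reduced. In particular $f$ is smooth outside a closed subset of codimension at least $2$.
\end{enumerate}
\end{thm}

Thus both parts of Conjecture \ref{conj:fib} fail. By (b), \cite[Conjecture 1.8]{Pet} fails too, and \cite[Question 3.6]{BFP2} has a negative answer. Either example shows that the question of Corvaja and Zannier has a negative answer for smooth projective varieties, over every number field, if the ground field may not be extended. We make no claim about the version that allows an extension.

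The points used to prove Theorem \ref{thm:A} lie on rational sections of $f$. Our third theorem says exactly when such points are enough.

\begin{thm}\label{thm:C}
Let $K$ be a field of characteristic zero and $f: Y\to Z$ a proper dominant morphism of smooth $K$-varieties with geometrically connected generic fibre. Put $F=R(Z)$ and
$$\Theta=\{\sigma(z): \sigma\in Y(F),\ z\in \dom(\sigma)(K)\}\subset Y(K).$$
Consider the following conditions.
\begin{enumerate}
\item[(a)] $Z$ has WHP over $K$.
\item[(b)] $Y_F$ has WHP over $F$.
\item[(c)] The homomorphism $\pi_1(Y_\oF)\to\pi_1(Y)$ is injective.
\end{enumerate}
If all three hold, then $\Theta$ is not strongly thin in $Y$. If $K$ is finitely generated, the converse is also true.
\end{thm}

Condition (c) is Petersen's extension property (EP). Theorem \ref{thm:subsets} gives a version of the first assertion for non-proper morphisms and for prescribed sets of sections and base points.

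\subsection{Strategy and outline of the paper}

Following \cite{CDJLZ} and \cite{Pet}, we call a ramified cover of $Y$ vertical if it is \'etale over the generic fibre, and horizontal otherwise. The proofs of \cite[Prop. 3.4]{BFP2} and \cite[Thm. 1.6]{Pet} pull the given covers back along one well-chosen section. The pullback of a horizontal cover may then be \'etale over $Z$, and this is why HP is needed there. We use many sections, each chosen so that its fibres generate new extensions of $R(Z)$. If a sufficiently general $z\in Z(K)$ were bad for all of them, these extensions would generate a geometrically connected \'etale cover of $Z$ that is too large to exist.

The counterexamples start from an elliptic curve $E$ of rank one. For a suitable prime $\ell$, no reduction of $E(K)$ contains $(\Zz/\ell)^2$. So the rational points of $B=E\times E$ never meet, modulo any good prime, the finite set $C$ of bases of $E[\ell]$. (The idea that reductions of a group of small rank are forced to be special also underlies the example of Jossen and Perucca \cite{JP}.) We construct a smooth projective variety $Y$ over $B$ with a double cover whose branch divisor is non-empty and lies over $C$. For rational points this cover behaves as if it were \'etale, and the Chevalley--Weil theorem shows that $Y(K)$ is strongly thin. Related uses of Chevalley--Weil occur in \cite{CSS} and \cite{CZ}.

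Section \ref{sec:prel} collects the results that we quote. Section \ref{sec:EP} establishes (EP) under the codimension condition, and Section \ref{sec:sections} contains the argument with many sections. Theorems \ref{thm:A} and \ref{thm:C} are proved in Section \ref{sec:AC}. Section \ref{sec:inv} constructs the double covers, and Section \ref{sec:B} proves Theorem \ref{thm:B}. Section \ref{sec:open} describes what remains open.

\section*{Notation}

All fields of definition have characteristic zero. A {\bf variety} is an integral separated scheme of finite type over a field, and $R(Z)$ is the function field of $Z$. A {\bf cover} is a finite surjective morphism of normal varieties; it is {\bf ramified} if it is not \'etale. If $Z$ is normal, a finite extension of $R(Z)$ is {\bf unramified over $Z$} if the normalization of $Z$ in it is \'etale over $Z$. This property passes to subextensions and composita. A normal variety with a rational point is geometrically integral. We write $\pi_1$ for the \'etale fundamental group.

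Let $S$ be a regular integral noetherian scheme and $Y$ a separated $S$-scheme of finite type. A point $\sigma\in Y(R(S))$ extends to a section over a largest open subset $\dom(\sigma)$ of $S$. It is {\bf near integral} if $\dom(\sigma)$ contains all points of codimension one, and $Y(S)^{(1)}$ denotes the set of such points. If $Y$ is proper over $S$, then $Y(S)^{(1)}=Y(R(S))$.

\section{Preliminaries}\label{sec:prel}

\subsection{Preliminaries on Hilbert properties}

\begin{fact}\label{fact:bc}
Let $Y$ be a normal geometrically integral $K$-variety.
\begin{enumerate}
\item[(a)] If $g: X\to Y$ is a ramified cover and $L/K$ is finite, then $g(X(L))\cap Y(K)$ is strongly thin in $Y$. (Every component of $X_L$ is ramified over $Y_L$, so this is \cite[Lemma 2.1]{BFP2}.)
\item[(b)] If $Y$ has WHP and $L/K$ is finitely generated, then $Y_L$ has WHP \cite[Cor. 3.3]{BFP2}.
\end{enumerate}
\end{fact}

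\begin{fact}\label{fact:known}
Let $K$ be finitely generated.
\begin{enumerate}
\item[(a)] An abelian variety over $K$ with a dense set of $K$-points has WHP \cite[Thm. 1.3]{CDJLZ}.
\item[(b)] A product of two smooth proper $K$-varieties with WHP has WHP \cite[Thm. 1.9]{CDJLZ}. A product of two $K$-varieties with HP has HP \cite[Cor. 3.4]{BFP1}.
\item[(c)] Let $X\to B$ be a surjective morphism of smooth projective $K$-varieties. If the set of $b\in B(K)$ such that $X_b$ is smooth, integral and has HP is not strongly thin, then $X$ has WHP (\cite[Thm. 1.3]{Jav}, \cite{Lug}).
\item[(d)] If $K$ is a number field and $E_1,E_2$ are elliptic curves of positive rank over $K$, then the Kummer surface $(E_1\times E_2)/\{\pm1\}$ has HP \cite[\S4.2]{Dem}. Note that HP is a birational invariant.
\end{enumerate}
\end{fact}

\begin{rema}\label{rema:etale}
If $Y'\to Y$ is an \'etale cover and $Y'$ has WHP, then $Y$ has WHP. Indeed, if $X\to Y$ is a ramified cover, each component of $X\times_Y Y'$ is \'etale and surjective over $X$, hence ramified over $Y'$. So preimages of strongly thin sets are strongly thin.
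\end{rema}

\begin{lemm}\label{lemm:dec}
Let $Z$ be a normal $K$-variety and $L/R(Z)$ a finite Galois extension. There is a strongly thin set $T\subset Z(K)$ such that the following holds for every $z\in Z(K)\setminus T$. The normalization of $Z$ in $L$ is \'etale above $z$, and if $H\subset\Gal(L/R(Z))$ is a decomposition group at $z$, then the fixed field $L^H$ is unramified over $Z$ and regular over $K$.
\end{lemm}

\begin{proof}
For an intermediate field $M$ let $Z^M$ be the normalization of $Z$ in $M$. Let $T$ consist of the $K$-points of the branch locus of $Z^L\to Z$ and of the images of $Z^M(K)$ for the finitely many $M$ that are ramified over $Z$. A point $z\notin T$ lifts to a $K$-point of $Z^M$ for $M=L^H$. Hence this $M$ is unramified, and $Z^M$ is geometrically integral.
\end{proof}

\subsection{Preliminaries on fundamental groups}

\begin{fact}\label{fact:pi}
\begin{enumerate}
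\item[(a)] The fundamental group of a variety over an algebraically closed field of characteristic zero is topologically finitely generated (by comparison with the complex topology, cf. \cite[XII.5.2]{SGA1}).
\item[(b)] (Purity.) Let $U$ be an open subset of a noetherian scheme $T$. Suppose that the local ring at each point outside $U$ is regular of dimension $\ge2$ or a complete intersection of dimension $\ge3$. Then restriction to $U$ is an equivalence between the categories of finite \'etale schemes over $T$ and over $U$ \cite[X.3.3, X.3.4]{SGA2}.
\item[(c)] For a proper scheme over a henselian local ring, restriction to the closed fibre is an equivalence between the categories of finite \'etale schemes \cite[Tag 0A48]{Stacks}.
\end{enumerate}
\end{fact}

We use the Chevalley--Weil theorem in the following standard form.

\begin{lemm}\label{lemm:CW}
Let $S$ be a regular integral scheme, separated and of finite type over $\Zz$, whose function field $K$ has characteristic zero. Let $\mathcal X\to\mathcal Y$ be a finite \'etale morphism of separated $S$-schemes of finite type. There is a finite Galois extension $L/K$ over which the fibres above all points of $\mathcal Y(S)^{(1)}$ split completely.
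\end{lemm}

\begin{proof}
By purity, each such fibre extends to a finite \'etale $S$-scheme, and its degree is bounded. The group $\pi_1(S)$ has only finitely many open subgroups of each index \cite[Thm. 2.8]{HH}.
\end{proof}

\section{The extension property (EP)}\label{sec:EP}

\begin{setup}\label{setup}
Let $K$ be a field of characteristic zero, $Y$ a normal and $Z$ a smooth $K$-variety, and $F=R(Z)$. Let $f: Y\to Z$ be dominant with geometrically connected generic fibre. Put $\Delta=\pi_1(Y_\oF)$, $\Pi=\pi_1(Y_F)$ and $\Gamma=\Gal(\oF/F)$, so that there is an exact sequence
$$1\to\Delta\to\Pi\xrightarrow{\ p\ }\Gamma\to1.$$
Let $N$ and $I$ be the kernels of the surjections $\Pi\to\pi_1(Y)$ and $\Gamma\to\pi_1(Z)$.
\end{setup}

The normalization of $Y$ in an \'etale cover of $Y_F$ is \'etale over $Y$ if and only if $N$ acts trivially on the corresponding $\Pi$-set. A point $\sigma\in Y(F)$ determines a section $s_\sigma:\Gamma\to\Pi$ of $p$ up to conjugation by $\Delta$. The section is canonical if the base point is the $\oF$-point given by $\sigma$.

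\begin{defi}[{\cite[Definition 4.1]{Pet}}]
The morphism $f$ {\bf satisfies (EP)} if $\Delta\to\pi_1(Y)$ is injective, that is, if $N\cap\Delta=1$.
\end{defi}

This does not depend on the base point. For smooth proper morphisms with a rational section it is \cite[Cor. 4.5]{Pet}. To allow singular fibres we combine Grothendieck's specialization argument \cite[Exp. X]{SGA1} with purity for complete intersections.

\begin{lemm}\label{lemm:local}
Let $R$ be a strictly henselian discrete valuation ring of residue characteristic zero, with fraction field $L$. Let $Y_R$ be a regular, proper and flat $R$-scheme with geometrically connected generic fibre, smooth over $R$ outside a closed subset of codimension $\ge3$. Then $\pi_1(Y_{\overline L})\to\pi_1(Y_R)$ is injective.
\end{lemm}

\begin{proof}
It is enough to show that every finite \'etale cover of $Y_{\overline L}$ is pulled back from $Y_R$. Let $\varpi$ be a uniformizer. The finite extensions of $L$ are the fraction fields $L_e$ of the rings $R_e=R[\varpi^{1/e}]$, so the cover is defined over $Y_{L_e}$ for some $e$.

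The scheme $Y_{R_e}$ is a hypersurface in the affine line over $Y_R$, so its local rings are complete intersections. It is smooth over $R_e$, hence regular, outside a closed subset of codimension $\ge 3$. In particular $\varpi^{1/e}$ is a uniformizer at the generic points of the closed fibre. By Abhyankar's lemma, after replacing $e$ by a multiple, the cover is unramified at these points. It therefore extends to an open subset of $Y_{R_e}$ containing all points of codimension $\le1$, and then to all of $Y_{R_e}$ by Fact \ref{fact:pi}(b). Since $Y_{R_e}$ and $Y_R$ have the same closed fibre, Fact \ref{fact:pi}(c) shows that it comes from $Y_R$.
\end{proof}

\begin{prop}\label{prop:EP}
In Setup \ref{setup} assume that $Y$ is smooth, that $f$ is proper and smooth outside a closed subset of codimension $\ge3$, and that $Y(F)\ne\emptyset$. Then $f$ satisfies (EP).
\end{prop}

\begin{proof}
Choose $\sigma\in Y(F)$, use it as base point, and put $s=s_\sigma$. Let $R\subset\oF$ be a strict henselization of the local ring of $Z$ at a point of codimension one. Let $L$ be its fraction field and $I_R=\Gal(\oF/L)$. By purity on $Z$, the groups $I_R$, for all such $R$, generate $I$ topologically.

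We have $\pi_1(Y_L)=\Delta\rtimes s(I_R)\subset\Pi$. The surjection $\pi_1(Y_L)\to\pi_1(Y_R)$ is injective on $\Delta$ by Lemma \ref{lemm:local}. It kills $s(I_R)$, because $\sigma$ extends to $\Spec(R)$ by properness and $\Spec(R)$ is simply connected. Hence
\begin{equation}\label{eq:ker}
\ker\bigl(\pi_1(Y_L)\to\pi_1(Y_R)\bigr)=s(I_R).
\end{equation}
Thus $s(I_R)$ and $\Delta$ are normal subgroups of $\pi_1(Y_L)$ with trivial intersection, and so they commute. It follows that $s(I)$ centralizes $\Delta$. As it is normalized by $s(\Gamma)$, it is a closed normal subgroup of $\Pi$.

Take an \'etale cover of $Y_F$ corresponding to a finite quotient of $\Pi/s(I)$, and let $X$ be the normalization of $Y$ in it. Normalization commutes with the pro-\'etale base change $Y_R\to Y$. So \eqref{eq:ker} shows that $X\to Y$ is \'etale at all points lying over points of codimension $\le1$ of $Z$. At a point of codimension one of $Y$ the morphism $f$ is smooth, hence flat, so the image of that point has codimension $\le 1$. By the Zariski--Nagata purity theorem $X\to Y$ is \'etale. This proves $N\subset s(I)$, and therefore $N\cap\Delta=1$.
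\end{proof}

\section{Pullback of covers along sections}\label{sec:sections}

We work in Setup \ref{setup}. A ramified cover $g: X\to Y$ is {\bf vertical} if $g_F: X_F\to Y_F$ is \'etale, and {\bf horizontal} otherwise. The next lemma is a group-theoretic form of \cite[Prop. 6.2(a)]{Pet}.

\begin{lemm}\label{lemm:vert}
Assume that $f$ satisfies (EP). Let $g: X\to Y$ be a vertical ramified cover and $\sigma\in Y(Z)^{(1)}$. For every $x\in X_F(\oF)$ above $\sigma$, the extension $F(x)/F$ is ramified over $Z$.
\end{lemm}

\begin{proof}
Use $\sigma$ as base point and put $s=s_\sigma$. The composite $\Gamma\xrightarrow{s}\Pi\to\pi_1(Y)$ factors through $\pi_1(\dom(\sigma))$, which equals $\pi_1(Z)$ by purity. Hence $s(I)\subset N$. By functoriality $p(N)\subset I$. So for $\nu\in N$ the element $\nu\cdot s(p(\nu))^{-1}$ lies in $N\cap\Delta=1$. We conclude that $N=s(I)$.

The group $\Pi$ acts transitively on the geometric fibre of $g$ above $\sigma$, and $\Gamma$ acts on it through $s$. If $F(x)$ were unramified over $Z$, then $N=s(I)$ would fix $x$. Being normal in $\Pi$, it would fix the whole fibre, and $g$ would be \'etale.
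\end{proof}

\begin{thm}\label{thm:subsets}
In Setup \ref{setup} assume that $f$ satisfies (EP). Let $\Sigma\subset Y(Z)^{(1)}$ be not strongly thin in $Y_F$, and let $\Omega\subset Z(K)$ be not strongly thin in $Z$. Then
$$\{\sigma(z): \sigma\in\Sigma,\ z\in\Omega\cap\dom(\sigma)\}$$
is not strongly thin in $Y$.
\end{thm}

\begin{proof}
Let $g_i: X_i\to Y$ be finitely many ramified covers, of degree at most $d$, and let $V\subset Y$ be a dense open subset. We may assume that all $g_i$ are \'etale over $V$. We must find $\sigma\in \Sigma$ and $z\in\Omega\cap\dom(\sigma)$ such that $\sigma(z)$ lies in $V$ and in none of the sets $g_i(X_i(K))$.

The variety $Z$ is geometrically integral, since it has a rational point. By Fact \ref{fact:pi}(a) the intersection of all open subgroups of index $\le d$ in $\pi_1(Z_\oK)$ has finite index, say $n$. Choose $m$ with $2^m>n$.

We construct points $\sigma_1,\dots,\sigma_m\in\Sigma\cap V(F)$ and finite Galois extensions $F=L_0\subset L_1\subset\dots\subset L_m$ of $F$ inside $\oF$. Suppose that $L_{j-1}$ is given. By Fact \ref{fact:bc}(a), applied to $Y_F$, we can choose $\sigma_j\in\Sigma\cap V(F)$ such that
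\begin{equation}\label{eq:new}
\sigma_j\notin g_i(X_{i,F}(L_{j-1}))\quad\mbox{for every horizontal }g_i.
\end{equation}
For every $i$ let $\Phi_{ij}\subset X_{i,F}(\oF)$ be the fibre above $\sigma_j$. Let $L_j$ be generated over $L_{j-1}$ by the fields of definition of all points of all the $\Phi_{ij}$.

Put $L=L_m$. Let $U\subset Z$ be a dense open subset on which every $\sigma_j$ is defined and takes values in $V$. Choose $z\in\Omega\cap U(K)$ outside the strongly thin set that Lemma \ref{lemm:dec} attaches to $L$, and let $H\subset\Gal(L/F)$ be a decomposition group at $z$. The pullback of $X_i$ along $\sigma_j|_U$ is a finite \'etale $U$-scheme with geometric generic fibre $\Phi_{ij}$. Therefore $\sigma_j(z)\in g_i(X_i(K))$ if and only if $H$ has a fixed point in $\Phi_{ij}$.

Suppose that none of $\sigma_1(z),\dots,\sigma_m(z)$ has the required property. Then for each $j$ there are an index $i(j)$ and a point $x_j\in\Phi_{i(j),j}$ fixed by $H$. The field $F_j=F(x_j)$ has degree $\le d$ over $F$. It lies in $L^H$, so it is unramified over $Z$. By Lemma \ref{lemm:vert} the cover $g_{i(j)}$ is horizontal. Now \eqref{eq:new} gives $F_j\not\subset L_{j-1}$, whereas $F_1\cdots F_{j-1}\subset L_{j-1}$. Hence the compositum $F'=F_1\cdots F_m$ satisfies
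$$[F':F]\ge2^m>n.$$
On the other hand $F'\subset L^H$ is regular over $K$, so $[F':F]=[F'\oK:F\oK]$. Each $F_j\oK$ corresponds to an open subgroup of index $\le d$ in $\pi_1(Z_\oK)$. Thus $[F'\oK:F\oK]\le n$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:C}}\label{sec:AC}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Put $F=R(Z)$. The generic fibre has an $F$-point, so it is geometrically connected and $f$ satisfies (EP) by Proposition \ref{prop:EP}. As $f$ is proper, $Y(Z)^{(1)}=Y(F)$. Apply Theorem \ref{thm:subsets} with $\Sigma=Y(F)$ and $\Omega=Z(K)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:ab}]
The generic fibre has WHP by Fact \ref{fact:known}(a), so Theorem \ref{thm:A} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The first assertion is again Theorem \ref{thm:subsets} with $\Sigma=Y(F)$ and $\Omega=Z(K)$. For the converse let $K$ be finitely generated. We show that $\Theta$ is strongly thin if one of the three conditions fails. We may assume $Y(F)\neq\emptyset$. Note first:
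\begin{itemize}
\item[($*$)] If $g: X\to Y$ is a cover and $\sigma\in Y(F)$ lifts to $X(F)$, then $\sigma(z)\in g(X(K))$ for all $z\in\dom(\sigma)(K)$.
\end{itemize}
Indeed the lift extends to $\dom(\sigma)$, because $g$ is finite and $\dom(\sigma)$ is normal.

Suppose that (a) fails. Let $Z'\to Z$ be a ramified cover and let $X$ be the normalization of $Y$ in the field $R(Y)\otimes_FR(Z')$. It agrees with $Y\times_ZZ'$ over a dense open subset of $Z$. If $X\to Y$ were \'etale, then pulling it back along some $\sigma\in Y(F)$ would show that $Z'$ is \'etale over $\dom(\sigma)$, and hence over $Z$ by purity. So $X\to Y$ is ramified. It follows that the preimage in $Y(K)$ of a strongly thin subset of $Z(K)$ is strongly thin. Thus $Y(K)$ is strongly thin.

Suppose that (b) fails. Then $Y(F)$ is covered by a proper closed subset of $Y_F$ and the $F$-points of finitely many ramified covers of $Y_F$. Take the closure of the former in $Y$, and the normalizations of $Y$ in the latter. By ($*$), these show that $\Theta$ is strongly thin.

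Suppose that (c) fails. Since $\Delta$ is topologically finitely generated, it has an open characteristic subgroup $\Delta'$ that does not contain $N\cap\Delta$. For each $\sigma\in Y(F)$ choose $s_\sigma$ and put $H_\sigma=\Delta'\cdot s_\sigma(\Gamma)$. This is an open subgroup of $\Pi$ with $H_\sigma\cap\Delta=\Delta'$, so it does not contain $N$. The corresponding cover $X_\sigma\to Y$ is therefore ramified, and $\sigma$ lifts to $X_\sigma(F)$. By ($*$) it remains to show that only finitely many groups $H_\sigma$ occur.

Let $\Pi_1$ be the normal core in $\Pi$ of one of them, so that $\Pi_1\cap\Delta=\Delta'$. The field $F$ is finitely generated and $Y_F$ is proper. Spread out $Y_F$ to a proper scheme, together with the \'etale cover defined by $\Pi_1$. Lemma \ref{lemm:CW} then gives an open subgroup $\Gamma_1\subset\Gamma$ with $s_\sigma(\Gamma_1)\subset\Pi_1$ for all $\sigma$. For $\gamma\in\Pi_1\cap p^{-1}(\Gamma_1)$ we get $\gamma\cdot s_\sigma(p(\gamma))^{-1}\in\Pi_1\cap\Delta=\Delta'$. So every $H_\sigma$ contains the open subgroup $\Pi_1\cap p^{-1}(\Gamma_1)$, and there are only finitely many of them.
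\end{proof}

\section{Double covers branched over a finite set}\label{sec:inv}

\subsection{A finite set that rational points avoid}

Let $K$ be finitely generated of characteristic zero, and let the number field $k$ be the algebraic closure of $\Qq$ in $K$.

\begin{lemm}\label{lemm:rank1}
There is an elliptic curve $E/k$ such that $E(K)=E(k)$ has rank one.
\end{lemm}

\begin{proof}
There are infinitely many pairwise non-isomorphic elliptic curves of rank one over $k$, by Koymans--Pagano \cite{KP} and Zywina \cite[Thm. 1.1]{Zyw}. Write $K=R(T)$ with $T$ smooth, projective and geometrically connected over $k$. If $E(K)\ne E(k)$, there is a non-constant morphism $T\to E$, so $E$ is an isogeny factor of the Picard variety of $T$. This excludes finitely many isogeny classes, and each contains finitely many isomorphism classes \cite[Cor. IX.6.2]{Sil2}.
\end{proof}

\begin{setup}\label{setup2}
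Fix $E$ as in Lemma \ref{lemm:rank1} and a prime $\ell$ that does not divide the order of the torsion subgroup of $E(K)$. Let $B=E\times_kE$. Let $C\subset B$ be the non-empty finite reduced subscheme whose geometric points are the bases of $E[\ell](\ok)\cong(\Zz/\ell)^2$.
\end{setup}

For $K=\Qq$ one can simply take $E: y^2+y=x^3-x$, for which $E(\Qq)\cong\Zz$, and $\ell=2$.

\begin{prop}\label{prop:avoid}
In Setup \ref{setup2} let $P$ be a smooth projective geometrically connected $k$-variety with a morphism $P\to B$, and let $\tau\ne\mathrm{id}$ be an involution of $P$ over $B$. Assume that $\Fix(\tau)$ is non-empty and lies over $C$. Let $\widetilde P$ be the blow-up of $P$ along $\Fix(\tau)$ and $Y=\widetilde P/\tau$. Then $Y$ is smooth and projective, and $Y_K$ does not have WHP.
\end{prop}

\begin{proof}
The locus $\Fix(\tau)$ is smooth and $\tau$ acts by $-1$ on its normal bundle. So the fixed locus of $\tau$ on $\widetilde P$ is the preimage of $\Fix(\tau)$, a non-empty smooth divisor. Hence $Y$ is smooth, and $g:\widetilde P\to Y$ is a double cover ramified exactly along this divisor. If $\alpha: Y\to B$ is the induced morphism, then $g$ is \'etale over $\alpha^{-1}(B\setminus C)$.

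Choose a regular integral affine scheme $S$ of finite type over $\Zz[1/\ell]$ with function field $K$, so small that the following holds. The curve $E_K$ extends to an elliptic curve $\mathcal E/S$. The variety $Y_K$ extends to a proper $S$-scheme $\mathcal Y$, and $\alpha$ to a morphism $\mathcal Y\to\mathcal B=\mathcal E\times_S\mathcal E$. If $\mathcal C\subset\mathcal B$ is the closed subscheme of bases of $\mathcal E[\ell]$, then $g$ extends to a finite \'etale cover of $\mathcal Y^0=\alpha^{-1}(\mathcal B\setminus\mathcal C)$.

Let $y\in Y(K)$ and let $s\in S$ have codimension one, with residue field $\kappa(s)$. By properness $y$ extends to an $\OO_{S,s}$-point of $\mathcal Y$. The image of the reduction homomorphism $E(K)\to\mathcal E(\kappa(s))$ is an extension of a cyclic group by a finite group of order prime to $\ell$. It cannot contain $(\Zz/\ell)^2$. Hence the reduction of $\alpha(y)\in E(K)^2$ does not lie in $\mathcal C$.

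This shows that $Y(K)=\mathcal Y^0(S)^{(1)}$. By Lemma \ref{lemm:CW} there is a finite extension $L/K$ with $Y(K)\subset g(\widetilde P(L))$. Since $g$ is ramified, $Y(K)$ is strongly thin by Fact \ref{fact:bc}(a).
\end{proof}

\subsection{Involutions with fixed points over the finite set}

\begin{defi}
An {\bf admissible family} over $k$ consists of a smooth projective $k$-variety $V$, a surjective morphism $\phi: V\to\Pp^1_k$ with geometrically connected generic fibre, and an involution $\tau$ of $V$ over $\Pp^1_k$, such that $\phi(\Fix(\tau))$ is finite and contains a $k$-point.
\end{defi}

We use resolution of singularities in its functorial form \cite[Thm. 3.36]{Kol}. It is projective, equivariant, and an isomorphism over the smooth locus.

\begin{prop}\label{prop:constr}
In Setup \ref{setup2} let $(V,\phi,\tau)$ be an admissible family. There exist a dense open subset $U\subset B\setminus C$, non-constant morphisms $u_1,u_2,u_3: U\to\Pp^1$, and a smooth projective geometrically connected $k$-variety $X$ over $B$ with an involution $\tau$ over $B$, such that:
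\begin{enumerate}
\item[(a)] the restriction of $X$ to $U$ is
$$X_U=\{(b,v_1,v_2,v_3)\in U\times V^3:\phi(v_j)=u_j(b)\mbox{ for }j=1,2,3\},$$
and $\tau$ acts on it diagonally on $V^3$;
\item[(b)] the fixed locus of $\tau$ on $X$ is non-empty and lies over $C$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose the coordinate on $\Pp^1$ so that $0\in\phi(\Fix(\tau))$. Let $h$ be a non-zero binary form over $k$ that vanishes on $\phi(\Fix(\tau))$. Let $\mathcal L$ be a very ample line bundle on $B$ such that $\mathcal I_C\otimes\mathcal L$ is globally generated. For a pair $(a,a')\in H^0(\mathcal I_C\otimes\mathcal L)\times H^0(\mathcal L)$ consider the following conditions:
\begin{itemize}
\item at every geometric point of $C$, the section $a$ vanishes to order exactly one and $a'$ does not vanish;
\item $h(a,a')$ does not vanish at any point of a prescribed finite subset of $(B\setminus C)(\ok)$.
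\end{itemize}
They define a non-empty Zariski open subset of an affine space, so they can be satisfied over $k$. We successively choose three such pairs $(a_j,a_j')$, with zero loci $D_j=\{h(a_j,a'_j)=0\}$. We arrange that $D_1\ne B$, that $D_2$ contains no geometric component of $D_1$, and that $D_3$ avoids the finite set $(D_1\cap D_2)\setminus C$. Then
$$D_1\cap D_2\cap D_3\subset C.$$

Put $u_j=a_j/a'_j$. These functions are regular near $C$ and vanish to order one there, so they are non-constant. Let $U\subset B\setminus C$ be the open set on which all $a'_j$ are non-zero and all $u_j$ take values above which $\phi$ is smooth with geometrically connected fibres. Then $X_U$, defined as in (a), is smooth and geometrically connected. Let $X'$ be its closure in $B\times V^3$ and $X\to X'$ the functorial resolution. This gives (a).

A fixed point of $X$ maps to a point $(b,v_1,v_2,v_3)$ of $X'$ with all $v_j\in\Fix(\tau)$. For each $j$, either $a_j(b)=a'_j(b)=0$ or $(a_j(b):a'_j(b))=\phi(v_j)$. In both cases $b\in D_j$. Hence $b\in C$.

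To find a fixed point on $X$ we use an equivariant arc. (This is the usual way to follow fixed points through a resolution, cf. the appendix by Koll\'ar and Szab\'o to \cite{RY}.) Let $v\in V(\ok)$ be a fixed point above $0$, and choose formal coordinates $z_i$ at $v$ with $\tau^*z_i=\pm z_i$. Substitute $z_i=\lambda_ie$ if the sign is $-$, and $z_i=\lambda_ie^2$ if it is $+$. For general $\lambda_i\in\ok$ we obtain $\gamma\in V(\ok[[e]])$ with
$$\gamma(-e)=\tau\gamma(e)\quad\mbox{and}\quad\phi(\gamma(e))\ne0.$$
The series $\phi(\gamma(e))$ is even and has no constant term, so it equals $(e\,\theta(e^2))^{2m}$ for some $m\ge1$ and some unit $\theta$. After the odd change of variable $e\mapsto e\,\theta(e^2)$ we may assume $\phi(\gamma(e))=e^{2m}$.

Next choose $\beta\in B(\ok[[e]])$ centred at a point of $C$, with tangent vector outside the kernels of $du_1,du_2,du_3$. Then $u_j(\beta(e))=e\,\theta_j(e)^{2m}$ with units $\theta_j$. Put
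$$\delta(e)=\Bigl(\beta(e^{2m}),\ \gamma\bigl(e\,\theta_1(e^{2m})\bigr),\ \gamma\bigl(e\,\theta_2(e^{2m})\bigr),\ \gamma\bigl(e\,\theta_3(e^{2m})\bigr)\Bigr).$$
We have $\phi(\gamma(e\,\theta_j(e^{2m})))=u_j(\beta(e^{2m}))$, and this series is non-constant. So $\delta$ is a $\ok((e))$-point of $X_U$, and it satisfies $\delta(-e)=\tau\delta(e)$. As $X$ is proper, $\delta$ extends to a $\ok[[e]]$-point of $X$, which satisfies the same identity. Its centre is a fixed point.
\end{proof}

\subsection{Two admissible families}

Let $\phi: W\to\Pp^1_k$ be the minimal regular model of the elliptic curve
$$y^2=x\bigl(x^2+(t^2-17)x+16\bigr)$$
over $k(t)$, and let $\tau$ be the involution of $W$ given by translation by the $2$-torsion point $(0,0)$.

\begin{lemm}\label{lemm:W}
\begin{enumerate}
\item[(a)] The family $(W,\phi,\tau)$ is admissible. Its fibres are reduced with at most nodes as singularities, and every fixed point of $\tau$ is a node of a fibre.
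\item[(b)] The point $(1,t)$ of the generic fibre has infinite order. For all but finitely many $t_0\in K$ the fibre $W_{t_0}$ is an elliptic curve on which $(1,t_0)$ has infinite order.
\end{enumerate}
\end{lemm}

\begin{proof}
The discriminant is $2^{12}(t^2-9)(t^2-25)$, so the fibres at $\pm3$ and $\pm5$ have type $I_1$. With $r=1/t$, the equation at infinity is $y^2=x(x^2+(1-17r^2)x+16r^4)$, which has multiplicative reduction. The section $(0,0)$ has order two in every fibre of the N\'eron model, as the characteristic is zero. Hence $\tau$ acts freely on the smooth locus of $\phi$. It fixes the unique node of $W_3$. This proves (a).

The fibre at $t=0$ is smooth, and there $(1,t)$ specializes to the point $(1,0)$ of order two. Specialization is injective on torsion and $(1,t)$ does not have order two, so it has infinite order. The last assertion is then clear for $t_0$ transcendental over $k$. For $t_0\in k$ it is Silverman's specialization theorem \cite[Thm. C]{Sil1}.
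\end{proof}

The second family is obtained by applying Lieberman's construction of Enriques involutions to the fibres of $W$.

\begin{lemm}\label{lemm:V}
There is an admissible family $(V,\phi,\tau)$ over $k$ such that $V_{t_0}$ is smooth, geometrically connected and has HP for all but finitely many $t_0\in k$.
\end{lemm}

\begin{proof}
Let $M$ be the elliptic curve $y^2=x^3-25x$. It has the point $(-4,6)$ of infinite order and the point $\mu=(0,0)$ of order two. On $W\times M$ consider the commuting involutions
$$\iota(w,q)=(-w,-q),\qquad\tau'(w,q)=(\tau w,\mu-q).$$
Let $V$ be the functorial resolution of $(W\times M)/\iota$, with the involution induced by $\tau'$.

Above a smooth fibre of $W$ this involution has no fixed point. Indeed $\tau'(w,q)=(w,q)$ would force $\tau w=w$, and $\tau'(w,q)=\iota(w,q)$ would force $\mu=0$. Now let $w$ be the node of $W_3$, and let $q\in M(\ok)$ satisfy $2q=\mu$. Then $(w,q)$ is fixed by $\tau'$ but not by $\iota$. Its image is a smooth point of the quotient, and so gives a fixed point of $V$ above $t=3$. Thus the family is admissible.

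For all but finitely many $t_0\in k$, the fibre $V_{t_0}$ is smooth and birational to $(W_{t_0}\times M)/\{\pm1\}$, and $W_{t_0}$ has positive rank. It has HP by Fact \ref{fact:known}(d).
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

We keep Setup \ref{setup2}. We construct the varieties over $k$ and then extend scalars to $K$. By Fact \ref{fact:known}(a), the surface $B$ has WHP over $k$ and over $K$. In both parts the density of $Y(K)$ is automatic, because $Z(K)$ is dense in $Z$ and the generic fibre has a dense set of $R(Z)$-points.

\begin{proof}[Proof of Part (a)]
Apply Proposition \ref{prop:constr} to the family $W$, and then Proposition \ref{prop:avoid} to the resulting variety $P=X$. We obtain a smooth projective variety $Y$ with a surjective morphism $f: Y\to B$ such that $Y_K$ does not have WHP.

Over $U$ the variety $X$ is the product of the three elliptic schemes $u_j^*W$, and $\tau$ is translation by a section of order two. So $Y_U=X_U/\tau$ is an abelian scheme of relative dimension three, isogenous to $X_U$. By Lemma \ref{lemm:W}(b), each of the three factors has a rational point of infinite order in its generic fibre. The same holds in the fibres over all $K$-points of a dense open subset of $U$. The corresponding fibres of $f_K$ are thus abelian varieties over finitely generated fields with a dense set of rational points. They have WHP by Fact \ref{fact:known}(a).
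\end{proof}

\begin{proof}[Proof of Part (b)]
Apply Proposition \ref{prop:constr} to the family $V$ of Lemma \ref{lemm:V}, and let $X\to B$ be the result. For every $k$-point $b$ of a dense open subset of $U$, the fibre
$$X_b=V_{u_1(b)}\times V_{u_2(b)}\times V_{u_3(b)}$$
has HP by Fact \ref{fact:known}(b). So $X$ has WHP over $k$ by Fact \ref{fact:known}(c). By Fact \ref{fact:bc}(b) it has WHP over every finitely generated extension of $k$.

Let $P=X\times_kW$, with the diagonal involution $\tau$ and the morphism $P\to X\to B$. The fixed locus is $\Fix(\tau|_X)\times\Fix(\tau|_W)$. It is non-empty and lies over $C$. By Proposition \ref{prop:avoid}, the variety $Y=\widetilde P/\tau$ is smooth and projective and $Y_K$ does not have WHP. The $\tau$-invariant morphism $\widetilde P\to W\to\Pp^1$ induces a surjective morphism $f: Y\to\Pp^1$.

Let $z$ be the generic point of $\Pp^1_K$, or a $K$-point outside the finite exceptional set of Lemma \ref{lemm:W}(b). Let $\kappa$ be its residue field. Then $W_z$ is an elliptic curve of positive rank over $\kappa$, on which $\tau$ acts freely. Hence
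$$X_\kappa\times_\kappa W_z\longrightarrow Y_z$$
is an \'etale double cover. Its source has WHP by Fact \ref{fact:known}(a) and (b). So $Y_z$ has WHP by Remark \ref{rema:etale}. The base $\Pp^1_K$ has HP by Hilbert's irreducibility theorem.

It remains to show that the fibres of $f$ are reduced, and we may work over $\ok$. The fibres of $P\to\Pp^1$ are reduced. So a component of a fibre of $\widetilde P\to\Pp^1$ that is not exceptional has multiplicity one, and so does its image in $Y$. An exceptional component lies over $Q\times\{w\}$, where $Q$ is a component of $\Fix(\tau|_X)$ and $w$ is a node of a fibre of $W$. A local parameter of $\Pp^1$ at $\phi(w)$ pulls back to the product of two formal coordinates of $W$ at $w$. So this component has multiplicity two. The quotient map $\widetilde P\to Y$ has ramification index two along it, so its image has multiplicity one.

The fibres of $f$ are therefore generically reduced Cartier divisors on a smooth variety, and hence reduced. As $f$ is flat and has only finitely many singular fibres, its non-smooth locus has codimension at least two.
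\end{proof}

\begin{rema}
In Part (b) let $Y^{\mathrm{sm}}\subset Y$ be the smooth locus of $f$. The morphism $Y^{\mathrm{sm}}\to\Pp^1$ is smooth and surjective and has the same generic fibre as $f$. By purity, ramified covers of $Y$ stay ramified over $Y^{\mathrm{sm}}$, so $Y^{\mathrm{sm}}_K$ does not have WHP. Thus properness cannot be dropped from Theorem \ref{thm:A} or from \cite[Thm. 1.6]{Pet}, even if the generic fibre is projective.
\end{rema}

\section{Discussion of open problems}\label{sec:open}

The obstruction in Proposition \ref{prop:avoid} depends on the rank of $E(K)$ and disappears over a field where $C$ has a rational point. So we do not know whether, under the hypotheses of Conjecture \ref{conj:fib}, the variety $Y$ must acquire WHP over a finite extension of $K$.

We also do not settle \cite[Conjecture 10.1]{Pet}. It predicts WHP for the N\'eron model, over an open subset of $\Pp^1$ over a number field, of a semistable elliptic curve of positive rank. If there is a bad fibre, then (EP) fails by \cite[Prop. 10.3]{Pet}. The last part of the proof of Theorem \ref{thm:C} uses only the properness of the generic fibre. It therefore shows that the rational points on sections form a strongly thin set in this case. Any proof of that conjecture has to produce rational points that lie on no section.

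\end{document}
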